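\documentclass[letterpaper,11pt,oneside,reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\e}{\varepsilon}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\I}{\mathbf{i}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\full}{\mathrm{full}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremintro}{Theorem}
\renewcommand*{\thetheoremintro}{\Alph{theoremintro}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

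\begin{document}

\title{Driven lattice gases on the half-line and universality of the Baik--Rains transition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider finite-range driven lattice gases on the positive integers, in contact with a reservoir, that have Bernoulli invariant measures and a strictly concave flux. We show that for every such gas, when the reservoir density is at or near its critical value, the stationary height function converges to the half-space KPZ fixed point. Neither integrability nor attractiveness is assumed. For a class of gases that contains ASEP and an open set of rates, and realizes every strictly concave polynomial flux, we also treat the empty initial condition. The number of particles then has Tracy--Widom GSE, Tracy--Widom GOE or Gaussian fluctuations, according to whether the reservoir density is above, at or below the critical value.

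The proof has two main ingredients. The first is an analytic continuation in the jump rates, which reduces an arbitrary gas to a monotone one with the same flux. The second is an asymptotic duality between any two of these monotone gases, obtained by Gaussian integration by parts.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A driven particle system fed by a reservoir undergoes a phase transition when the reservoir density crosses the density of maximal flux \cite{Kru91}. The fluctuations of the current near this transition are expected to be independent of the microscopic rules. They should be those of the Kardar--Parisi--Zhang (KPZ) class \cite{KPZ86} in the presence of a wall \cite{Kar85}. Baik and Rains \cite{BR01} found the limit laws in a solvable last passage model: Gaussian on one side of the transition, Tracy--Widom GSE on the other, and Tracy--Widom GOE at the critical point.

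For the totally asymmetric simple exclusion process (TASEP) on the half-line, this picture was established in \cite{BBCS18}. Barraquand, Borodin, Corwin and Wheeler \cite{BBCW18} went beyond Pfaffian models by proving the GOE limit for ASEP. The full transition was later obtained for the log-gamma polymer and the KPZ equation \cite{IMS22}, and for ASEP and the stochastic six-vertex model \cite{He23}. The limiting space-time objects, the half-space KPZ fixed point and the half-space directed landscape, were constructed in \cite{Zha24} and \cite{DZ26}, and \cite{Che26} proves convergence for polynuclear growth. All of these models are exactly solvable. For half-space models that are not, the results we know of concern convergence to the KPZ equation, in a regime of weak nonlinearity (see e.g.\ \cite{Yan26}). On the full line, a comparison of finite-range exclusion processes with TASEP was introduced in \cite{QS23}, and bounds on the diffusivity of general lattice gases were proved in \cite{QV13}.

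In this paper we prove that the half-space limits are universal. Theorem \ref{th:A} gives convergence to the half-space KPZ fixed point, from stationary initial data, for every nondegenerate finite-range lattice gas with Bernoulli invariant measures and strictly concave flux. Theorem \ref{th:B} gives the whole Baik--Rains transition, from the empty initial condition, for a class that contains an open set of such gases. To our knowledge these are the first limit theorems of this kind for half-space models without an exact solution. Integrability enters only through the known limits of TASEP and exponential last passage percolation.

The first ingredient removes the need for monotonicity. If two gases have the same flux, the difference of their generators is bounded by the Dirichlet form. Correlation functions are therefore bounded and analytic in a complex neighbourhood of the segment joining the two gases, uniformly in the scale. For every concave flux we construct an open set of gases with strong monotonicity properties, which we call ordered. By Vitali's theorem, a limit theorem for ordered gases propagates to all gases.

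The second ingredient compares two ordered gases. We take independent stationary height functions, one for each gas, and pair them through the minimum of their sum. We show that the pairing is asymptotically unchanged when time is transferred from one gas to the other (Theorem \ref{th:duality}). For two copies of TASEP this is the skew time reversibility of \cite{MQR21,Zha24}. In general the error is controlled by the probability that a minimum of one Brownian-like path falls close to a maximum of another, and these two events are negatively correlated. The argument is modelled on the doubling of variables for viscosity solutions \cite{CL83}.

\subsection*{Lattice gases with an open boundary}
Fix $R\ge2$, and write $|a|=a_1+\dots+a_R$ for $a\in\{0,1\}^R$. A \emph{lattice gas} is given by rates $c(a,b)\ge0$, defined for $a\ne b$ with $|a|=|b|$. It is the Markov process on configurations $\eta\in\{0,1\}^{\Z}$ in which each block of $R$ consecutive sites switches from state $a$ to state $b$ at rate $c(a,b)$. Let $\nu_\rho$ be the Bernoulli product measure of density $\rho$, and let $\chi(\rho)=\rho(1-\rho)$. The \emph{flux} is the polynomial
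\[
j(\rho)=\sum_{a,b}\nu_\rho(a)\,c(a,b)\sum_{i=1}^R i\,(b_i-a_i).
\]
We make three assumptions.
\begin{itemize}
\item[(H1)] The measure $\nu_\rho$ is invariant for some $\rho\in(0,1)$.
\item[(H2)] If $\eta'\neq\eta$ is obtained from $\eta$ by exchanging two neighbouring sites, then at least one of the transitions $\eta\to\eta'$ and $\eta'\to\eta$ has positive rate.
\item[(H3)] $j''<0$ on $[0,1]$.
\end{itemize}
These hold, for instance, for every finite-range exclusion process with positive drift that allows nearest neighbour jumps. They also hold when a particle jumps from $x$ to an empty site $x+1$ at rate $1+\beta(\eta_{x-1}+\eta_{x+2})$, with $-1/4<\beta<1/2$. This last gas has flux $\chi(\rho)(1+2\beta\rho)$ and is not attractive unless $\beta=0$.

The \emph{half-line gas with reservoir density $\varrho$} lives on $\Z_{>0}$. When a block contains sites $x\le0$, their occupation variables are sampled afresh from $\nu_\varrho$ at each attempted transition. For ASEP this is Liggett's boundary condition \cite{Lig75}, and $\varrho=1/2$ is the case studied in \cite{BBCW18}. The height function at time $\tau$ is defined on $\Z_{\ge0}$ by $h_\tau(x)-h_\tau(x-1)=\eta_x(\tau)$, where $-h_\tau(0)$ is the net number of particles that have entered the system.

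Since $j(0)=j(1)=0$, the flux has a unique maximizer $\varrho_*\in(0,1)$. Put
\[
j_*=j(\varrho_*),\qquad \chi_*=\chi(\varrho_*),\qquad \Gamma=|j''(\varrho_*)|,\qquad \sigma=\sqrt{\chi_*/2}.
\]
For a large parameter $N$ and a fixed $\varpi\in\R$, we use the scalings
\begin{equation}\label{eq:scaling}
T=\frac{N^3}{2\sigma\Gamma},\qquad \varrho=\varrho_*+\frac{2\sigma\varpi}{N},\qquad H(t,x)=\frac{h_{tT}(xN^2)-\varrho_*xN^2+j_*tT}{\sigma N}.
\end{equation}
Let $\cL^{\varpi}$ be the half-space directed landscape (see Section \ref{sec:landscape}). Let $B$ be an independent Brownian motion with variance $2$ and drift $2\varpi$. The stationary half-space KPZ fixed point is
\[
\mathfrak h^{\varpi}(0,y)=B(y),\qquad \mathfrak h^{\varpi}(t,y)=\sup_{x\ge0}\big(B(x)+\cL^{\varpi}(x,0;y,t)\big).
\]

\begin{theoremintro}\label{th:A}
Consider any lattice gas satisfying \textup{(H1)--(H3)} and any $\varpi\in\R$. Start the half-line gas from $\nu_\varrho$. Under the scalings \eqref{eq:scaling}, $H$ converges to $\mathfrak h^\varpi$ as $N\to\infty$, in the sense of finite-dimensional distributions in space and time.
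\end{theoremintro}

\subsection*{The empty initial condition}
Ordered gases are introduced in Definition \ref{def:ordered}. A simple example is the following. At rate one, each block of $R$ sites rearranges its particles, and the new state $b$ is chosen with probability proportional to $1+\e\sum_i(i-\frac{R+1}{2})b_i$, with $\e>0$ small. For $R=2$ this is ASEP, which is ordered for every asymmetry. By Proposition \ref{prop:existence}, every strictly concave polynomial vanishing at $0$ and $1$ is the flux of an ordered gas that stays ordered under all small changes of its rates respecting (H1).

\begin{theoremintro}\label{th:B}
Consider an ordered gas on the half-line, started empty. Let $\mathsf N(\tau)$ be the number of particles at time $\tau$, and let
\[
\mathcal X(\tau)=\frac{j_*\tau-\mathsf N(\tau)}{(\chi_*^2\,\Gamma\,\tau/2)^{1/3}}.
\]
\begin{enumerate}
\item If $\varrho>\varrho_*$, then $\mathcal X(\tau)$ converges weakly to the Tracy--Widom GSE distribution.
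\item If $\varrho=\varrho_*$, then $\mathcal X(\tau)$ converges weakly to the Tracy--Widom GOE distribution.
\item If $0<\varrho<\varrho_*$, then $(\mathsf N(\tau)-j(\varrho)\tau)/\sqrt{\chi(\varrho)j'(\varrho)\tau}$ converges weakly to a standard Gaussian.
\item Under the scalings \eqref{eq:scaling}, for each $t>0$, the finite-dimensional distributions of $H(t,\cdot)$ converge to those of $\cL^\varpi(0,0;\cdot,t)$.
\end{enumerate}
\end{theoremintro}

The Tracy--Widom laws are normalized as in \cite{BBCS18}. For ASEP with rates $1$ and $q$ we have $\chi_*^2\Gamma/2=(1-q)/16$, and part (2) is Theorem A of \cite{BBCW18}.

\begin{remark}
The proof of (1) bounds the height function between those for reservoir densities $\varrho$ and $1$. It therefore applies to any reservoir, even one with memory, whose samples dominate independent $\nu_\varrho$ samples for some $\varrho>\varrho_*$.
\end{remark}

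\begin{remark}
We expect Theorem \ref{th:B} to hold under (H1)--(H3) alone, but we do not prove this. Our analytic continuation takes place in $L^2(\nu_\varrho)$ and does not reach the empty initial condition.
\end{remark}

\subsection*{Outline of the paper}
Section \ref{sec:prelim} collects identities valid for all gases, and the facts that we need about the landscape. In Section \ref{sec:ordered} we construct ordered gases and carry out the analytic continuation. Section \ref{sec:apriori} contains estimates for ordered gases on the KPZ scale. The duality is proved in Section \ref{sec:duality}. Theorems \ref{th:A} and \ref{th:B} are deduced in Sections \ref{sec:stationary} and \ref{sec:transition}.

\section{Lattice gases and the half-space directed landscape}\label{sec:prelim}

\subsection{Notations}
A height function is an integer-valued function on $\Z$ or $\Z_{\ge0}$ with increments in $\{0,1\}$. We interpolate it linearly and omit integer parts. A transition of the block $\{x+1,\dots,x+R\}$ changes the heights only at $x+1,\dots,x+R-1$. Unless stated otherwise, a random initial height function vanishes at $0$. An event holds with \emph{overwhelming probability} if its complement has probability $O(N^{-p})$ for every $p$. We use finite speed of propagation in its usual form: if $K\ge C\tau$, then the initial data and clocks at distance more than $K$ from a site affect it before time $\tau$ with probability at most $(C\tau/K)^{cK}$.

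\subsection{Divergence and flux}
For real rates $c$, possibly signed, define the divergence $d(b)=\sum_a\big(c(a,b)-c(b,a)\big)$. Let $L$ be the generator on $\Z$, and let $d_x$ be $d$ evaluated on the block $\{x+1,\dots,x+R\}$. Since $\nu_\rho(a)$ depends only on $|a|$, we have for local $F$
\begin{equation}\label{eq:div}
\EE_\rho[LF]=\sum_x\EE_\rho[F\,d_x],\qquad j(\rho)=\EE_\rho\Big[d_0\sum_{i=1}^R i\,\eta_i\Big].
\end{equation}

\begin{lemma}\label{lem:gradient}
Assumption \textup{(H1)} holds if and only if $d(b)=w(b_2,\dots,b_R)-w(b_1,\dots,b_{R-1})$ for some function $w$. In that case every $\nu_\rho$ is invariant, and $j(\rho)=\chi(\rho)\,\partial_\rho\EE_\rho[w]$.
\end{lemma}
\begin{proof}
Expand $d$, which has mean zero, in the orthogonal functions $\prod_{i\in A}(\eta_i-\rho)$. By \eqref{eq:div}, invariance of $\nu_\rho$ says that the coefficients sum to zero over the translates of each set $A$. This is equivalent to the stated form of $d$, which does not involve $\rho$. Inserting it in \eqref{eq:div} gives $j(\rho)=\sum_i\mathrm{Cov}_\rho(w,\eta_i)$.
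\end{proof}

A function $v$ of the height has \emph{charge} $\lambda\in\R$ if $v(h+1)=e^{\I\lambda}v(h)$. The functions of a given charge form a copy of $L^2(\nu_\varrho)$, on which the dynamics acts. We regard functions of $h|_{\Z_{\ge0}}$ as functions of a height on $\Z$. The half-line generator is then $v\mapsto\EE_\varrho[Lv\mid\eta_1,\eta_2,\dots]$, and it has the same bilinear form as $L$.

Let $L^*$ have rates $c(b,a)$. For local $u,v$ of opposite charges, the computation behind \eqref{eq:div} gives $\EE_\varrho[u\,Lv]=\EE_\varrho[v\,L^*u]$. Hence $\nu_\varrho$ is invariant for the half-line gas, and the time reversal is the half-line gas of $L^*$, whose flux is $-j$. Let $h^x$ be $h$ with $\eta_x$ and $\eta_{x+1}$ exchanged. By (H1) and (H2),
\begin{equation}\label{eq:energy}
-\operatorname{Re}\EE_\varrho[\bar v\,Lv]\ge c\,\mathcal D(v),\qquad \mathcal D(v):=\sum_{x\in\Z}\EE_\varrho|v(h^x)-v(h)|^2,
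\end{equation}
where $c>0$ depends neither on the charge nor on $\varrho$.

The next identity is the analogue for lattice gases of an identity of Rains \cite{Rai00} and of Emrah, Janjigian and Sepp\"al\"ainen \cite{EJS20}; see \cite{LS23} for ASEP. Write $\rho(\mu)=e^\mu/(1+e^\mu)$.

\begin{proposition}\label{prop:mgf}
Assume \textup{(H1)}. Let $h^{\mu,\mu'}$ be the gas on $\Z$ started from the product measure with density $\rho(\mu)$ on $\Z_{\le0}$ and $\rho(\mu')$ on $\Z_{>0}$. Then
\begin{equation}\label{eq:mgf}
\EE\,e^{(\mu-\mu')h^{\mu,\mu'}_\tau(y)}=\exp\int_{\mu'}^{\mu}\varphi(m)\,\mathrm dm,\qquad\varphi(m)=y\rho(m)-\tau j(\rho(m)).
\end{equation}
The same holds, for $y\ge0$, for the half-line gas with reservoir density $\rho(\mu)$ started from $\nu_{\rho(\mu')}$.
\end{proposition}
\begin{proof}
Put $\lambda=\mu-\mu'$. A transition that changes $h(0)$ by $k$ multiplies the initial probability of the block by $e^{\lambda k}$. So for a local function $F$ of $\eta$,
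\[
\EE\big[L(e^{\lambda h(0)}F)\big]=\sum_x\EE[F\,d_x]=\big(\EE_{\rho(\mu')}[w]-\EE_{\rho(\mu)}[w]\big)\EE[F]=-\EE[F]\int_{\mu'}^\mu j(\rho(m))\,\mathrm dm.
\]
The tilted generator is a bounded perturbation of $L$, so local functions are a core for it. Hence $\EE[e^{\lambda h_\tau(0)}F(\eta(\tau))]=e^{-\tau\int j}\,\EE[F]$. Taking $F=e^{\lambda(h(y)-h(0))}$ gives \eqref{eq:mgf}. On the half-line, use the same display for functions $F$ of the positive sites.
\end{proof}

\subsection{The landscape}\label{sec:landscape}
For $\varpi\in\R\cup\{\infty\}$, we denote by $\cL^\varpi(x,s;y,t)$, with $x,y\ge0$ and $s<t$, the half-space directed landscape of \cite{DZ26} with their parameter $\rho$ equal to $-\varpi$. It is the locally uniform limit of rescaled half-space exponential last passage times, whose diagonal weights have rate $\alpha=\frac12+2^{-4/3}\varpi n^{-1/3}$, or any fixed rate $\alpha>\frac12$ if $\varpi=\infty$ \cite[Theorem 1.1]{DZ26}. In particular, it is stationary in time and independent over disjoint time intervals. We use the following facts.
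\begin{itemize}
\item[(L1)] The height function of half-line TASEP satisfies $H(t,y)=\max_x(H(0,x)+\mathbf G_t(x,y))$ for a random kernel $\mathbf G$. Under \eqref{eq:scaling}, $\mathbf G_t(x,y)$ converges in law to $\cL^\varpi(x,0;y,t)$, uniformly on compact sets \cite[Theorem 1.3]{DZ26}.
\item[(L2)] $\cL^\varpi$ is continuous, and $\cL^\varpi(x,r;y,t)=\max_z(\cL^\varpi(x,r;z,s)+\cL^\varpi(z,s;y,t))$ for $r<s<t$. For all $u=(x,s;y,s+t)$ with $t$ in a bounded set,
\[
|\cL^\varpi(u)+(x-y)^2/t|\le \mathsf M\,t^{1/3}\log^2(2\|u\|/t),
\]
where $\PP(\mathsf M>r)\le2e^{-cr^{3/2}}$ \cite[Theorem 1.6 and Proposition 1.7]{DZ26}.
\item[(L3)] The law of $\cL^\varpi(0,0;0,1)$ is the GOE law for $\varpi=0$ and the GSE law for $\varpi=\infty$. For finite $\varpi$ it is the Baik--Rains crossover law, which tends to the GSE law as $\varpi\to\infty$ \cite{BR01,BBCS18}.
\item[(L4)] The $\cL^\varpi$, $\varpi\in\mathbb Q$, can be coupled so that $\cL^\varpi\to\cL^0$ locally uniformly as $\varpi\to0$. For each $\e>0$ there is a coupling in which $\cL^1(x+\e,s;y+\e,t)\ge\cL^\infty(x,s;y,t)$ for all arguments.
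\end{itemize}
Both parts of (L4) follow by taking joint subsequential limits of last passage times. For the first, write the diagonal weights as $E_i/\alpha$. Passage times are convex in $1/\alpha$, so the limits are convex in $\varpi$. For the second, paths kept at a fixed distance or more from the diagonal see a half-space model with $\alpha=1$.

\section{Ordered lattice gases}\label{sec:ordered}

\subsection{Definition and existence}
A map $\Phi:\{0,1\}^R\to\{0,1\}^R$ with $|\Phi a|=|a|$ acts on height functions on $\{0,\dots,R\}$, keeping their endpoints fixed. We call it \emph{monotone} if it preserves both the sitewise order on occupation variables and the pointwise order on height functions.

\begin{definition}\label{def:ordered}
A gas satisfying (H1)--(H3) is \emph{ordered} if $c(a,b)=\gamma_0\,\PP(\Phi a=b)$, for a constant $\gamma_0>0$ and a random monotone map $\Phi$ with the following property. Let $a^1\le a^2\le a^3$, and put $k=|a^2|-|a^1|$ and $n=|a^3|-|a^1|$. List from left to right the $n$ sites where $\Phi a^1$ and $\Phi a^3$ differ. Let $m(i)$ be the number of particles of $\Phi a^2$ on the first $i$ of them. Then
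\begin{equation}\label{eq:bias}
\EE\big[m(i)\,\big|\,\Phi a^1,\Phi a^3\big]<ik/n\qquad\text{whenever }0<i<n\text{ and }0<k<n.
\end{equation}
\end{definition}

Condition \eqref{eq:bias} says that second class particles tend to land to the right of third class particles. It is a variant of the microscopic concavity of \cite{BS10,BKS12}. For ASEP with rates $1$ and $q\in[0,1)$, the map $\Phi$ sorts two sites, and \eqref{eq:bias} reads $q/(1+q)<1/2$. In particular TASEP is ordered.

\begin{proposition}\label{prop:existence}
Let $j$ be a polynomial with $j(0)=j(1)=0$ and $j''<0$ on $[0,1]$. For every large $R$ there is an ordered gas $M$ with block size $R$ and flux $j$, such that every gas with block size $R$ that satisfies \textup{(H1)} and has rates close enough to those of $M$ is ordered.
\end{proposition}
\begin{proof}
\textit{Step (1): Monotone maps.} For a permutation $\pi$ of $\{1,\dots,R\}$, let $\pi[k]$ be the configuration occupying the sites $\{i:\pi_i\le k\}$. Define $\Phi_\pi a=\pi[|a|]$. Any two outputs of $\Phi_\pi$ are sitewise comparable. The difference of two output heights is thus monotone across the block, and lies between its values at the endpoints. So $\Phi_\pi$ is monotone.

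Let $0<k<R$, and let $\pi'$ be $\pi$ with the values $k$ and $k+1$ exchanged. Then $\pi'[l]=\pi[l]$ for $l\neq k$, while $\pi'[k]$ is obtained from $\pi[k]$ by moving one particle. Suppose that $\pi'[k]$ has the higher height function. Let $\mathcal U$ be a set of $k$-particle configurations that is increasing for the height order. Let $\Phi$ equal $\pi'[k]$ on $\mathcal U$, and $\Phi_\pi$ elsewhere. This map is also monotone. Indeed, outputs with different particle numbers are still comparable. For two ordered inputs with $k$ particles, either the endpoint heights agree and we use that $\mathcal U$ is increasing, or they differ by at least one and we use that the heights of $\pi[k]$ and $\pi'[k]$ differ by at most one.

Let $\mathfrak A$ be the set of maps of these two kinds, and identify a map with the matrix $\mathbf 1_{\Phi a=b}$. The differences $\Phi-\Phi_\pi$ are the matrices $\mathbf 1_{\mathcal U}(a)(\mathbf 1_{b=\pi'[k]}-\mathbf 1_{b=\pi[k]})$. Indicators of increasing sets span all functions on a finite poset. So these differences span all matrices that conserve particles and have zero row sums.

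\textit{Step (2): A gas with flux $j$.} Choose $\gamma>0$ so that $j-\gamma\chi$ still has negative second derivative on $[0,1]$. Write this polynomial as $\EE\,\Psi(\mathrm{Bin}(R,\rho))$, so that $\Psi(0)=\Psi(R)=0$. The second differences of $\Psi$ are proportional to the Bernstein coefficients of $(j-\gamma\chi)''$, which are negative for large $R$. Hence $\Psi'(k):=\Psi(k)-\Psi(k-1)$ is decreasing. Put $\bar\imath=(R+1)/2$ and
\[
\phi(\pi)=\Psi'(\pi_R)-\Psi'(\pi_1)-\gamma'\sum_i(i-\bar\imath)\pi_i,\qquad\text{where }\ \frac{\gamma'R}{2}\sum_i(i-\bar\imath)^2=\gamma.
\]
For small $\e>0$, let $P_0$ give weight $(1+\e\phi(\pi))/R!>0$ to $\Phi_\pi$, and take $\gamma_0=1/\e$. The divergence at a configuration $b$ with $0<k=|b|<R$ is the uniform average of $\phi$ over $\{\pi:\pi[k]=b\}$, namely
\[
d(b)=\frac{R\,\Psi(k)}{k(R-k)}(b_R-b_1)+\frac{\gamma'R}2\sum_i(i-\bar\imath)b_i.
\]
The first term equals $G(k-b_1)-G(k-b_R)$, where $G$ has increments $R\Psi(k)/(k(R-k))$. The second is linear, with coefficients summing to zero. So (H1) holds by Lemma \ref{lem:gradient}. For a uniform configuration of $k$ particles on $n$ sites,
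\begin{equation}\label{eq:cov}
\mathrm{Cov}\Big(\sum_i\omega_ib_i,\sum_i\omega'_ib_i\Big)=\frac{k(n-k)}{n(n-1)}\sum_i(\omega_i-\bar\omega)\,\omega'_i,
\end{equation}
where $\bar\omega$ is the average of the $\omega_i$. With \eqref{eq:div}, this shows that the flux is $\EE\,\Psi(\mathrm{Bin}(R,\rho))+\gamma\chi=j$.

Now condition on $\Phi a^1$ and $\Phi a^3$. The probability that $\Phi a^2-\Phi a^1$ occupies a given $k$-element set $A$ is proportional to $\mathrm{const}+\e\sum_{i\in A}\omega_i$. Here $\omega_i=\beta(\mathbf 1_{i=R}-\mathbf 1_{i=1})+\gamma'ni/2$, and $\beta\ge0$ because $\Psi'$ is decreasing. As $\omega$ is strictly increasing, \eqref{eq:cov} gives \eqref{eq:bias}.

\textit{Step (3): Perturbation.} Under $P_0$, every nested pair with the right particle numbers occurs as $(\Phi a^1,\Phi a^3)$ with positive probability. So \eqref{eq:bias} holds for all laws on $\mathfrak A$ near $P_0$. Let $P_1$ be uniform on $\mathfrak A$. The differences $\Phi_{\pi'}-\Phi_\pi$ change the column sums for one particle number at a time. Hence there is a signed measure $P_2$ of mass one on the maps $\Phi_\pi$ whose matrix has the same column sums as that of $P_1$.

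For small $\e'>0$, the law $P=P_0+\e'(P_1-P_2)$ charges all of $\mathfrak A$, satisfies \eqref{eq:bias}, and gives the same divergence as $P_0$. Let $M$ be the corresponding gas. All its rates are positive, so (H2) holds. By Step (1), rates near those of $M$ come from a probability law on $\mathfrak A$ near $P$. Finally, (H2) and (H3) are open conditions.
\end{proof}

\subsection{Analytic continuation}

\begin{proposition}\label{prop:vitali}
Fix $\varpi$ and finitely many points $(t_k,x_k)$. Suppose that for every ordered gas started from $\nu_\varrho$, the vector $(H(t_k,x_k))_k$ converges weakly to one and the same limit. Then this holds for every gas satisfying \textup{(H1)--(H3)}.
\end{proposition}
\begin{proof}
Let $L$ be such a gas. We may enlarge its block size without changing the process. Let $M$ be given by Proposition \ref{prop:existence}, with the same flux and block size. Set $L_z=M+z(L-M)$.

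We first prove a sector condition, as in \cite{Var95}. The signed rates of $L-M$ have zero flux. By Lemma \ref{lem:gradient}, we may choose their function $w$ with $\EE_\rho[w]=0$ for all $\rho$. Then $w$ sums to zero over the configurations with each given number of particles. It is therefore the divergence of the rates $c'(a,b)=w(b)/\binom{R-1}{|b|}$ on $R-1$ sites. In each block, add $c'$ on the first $R-1$ sites and subtract it on the last $R-1$ sites. The generator is unchanged, and we obtain $L-M=\sum_xA_x$, where each block matrix $A_x$ has zero row sums and zero column sums. So $|\EE[\bar vA_xv]|$ is at most a constant times the mean conditional variance of $v$, given the heights outside the interior of the block. Summing over $x$,
\[
|\EE[\bar v\,(L-M)v]|\le C\,\mathcal D(v).
\]
By \eqref{eq:energy}, it follows that $\operatorname{Re}\EE[\bar vL_zv]\le0$ for all $z$ in a connected complex neighbourhood $\Omega$ of $[0,1]$. This neighbourhood depends neither on $N$ nor on the charge.

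Place a second reservoir of density $\varrho$ beyond the site $N^4$. This compresses $L_z$ to the functions of $h|_{[0,N^4]}$. For each charge we get a finite matrix, affine in $z$, that generates contractions when $z\in\Omega$. By the Markov property, $\EE\exp(\I\sum_k\lambda_kH(t_k,x_k))$ is a matrix element of a product of these semigroups and of multiplications by functions of modulus one. It th\mbox{}us extends to an analytic function $F_N(z)$ with $|F_N|\le1$ on $\Omega$.

For $z\in[0,1]$, the second reservoir changes $F_N(z)$ by $o(1)$. For small $z\ge0$, the gas $L_z$ is ordered and has flux $j$, so $F_N(z)$ converges to a limit independent of $z$. By Vitali's theorem, $F_N(1)$ converges to the same limit.
\end{proof}

\section{Estimates for ordered gases}\label{sec:apriori}

In this section the gas is ordered.

\subsection{The coupling}
Give each block a Poisson clock of rate $\gamma_0$. At each ring, apply an independent copy of $\Phi$, the same for all initial conditions. This defines the flow $S^\Z_\tau$ on $\Z$. The half-line flow $S^\varrho_\tau$ is defined in the same way, with one addition. Just before each ring of a block containing both $0$ and $1$, we \emph{reset} the sites $x\le0$ to a fresh sample of $\nu_\varrho$, keeping $h(0)$. The samples are coupled monotonically in $\varrho$. We write $S^\full$ when $\varrho=1$.

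All these flows commute with the addition of constants and preserve both orders. We also have:
\begin{itemize}
\item[(M1)] On $\Z_{\ge0}$, $S^{\varrho'}_\tau f\le S^\varrho_\tau f$ for $\varrho\le\varrho'$, and $S^\full_\tau f\le S_\tau^\Z f$.
\item[(M2)] If the increments of $g$ dominate those of $f$, then $S^\varrho_\tau g(y)-S^\varrho_\tau f(y)$ is nondecreasing in $y$. At $y=0$ it is nondecreasing in $\tau$.
\end{itemize}
The last statement holds because discrepancies can leave through the reservoir but cannot enter.

For an interval $J$, let $f^J$ be the lowest height function equal to $f$ on $J$. It is obtained by filling the sites to the left of $J$ and emptying those to the right. Let $\mathsf e\equiv0$ be the empty configuration.

The next lemma shows that the flows almost commute with maxima. The exponential in its proof is suggested by the G\"artner transform of ASEP \cite{Gar88}.

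\begin{lemma}\label{lem:max}
There is $\theta>0$ with the following property. Let $g^1,g^2,g^3$ be coupled evolutions such that $\eta^1\le\eta^2\le\eta^3$ and $g^2\le g^1\vee g^3$ at time $0$. Let $\mathsf E$ be the event $\{g_\tau^2(y)>g^1_\tau(y)\vee g^3_\tau(y)+r\}$.
\begin{enumerate}
\item[(a)] If all three use the same flow, then $\PP(\mathsf E)\le2e^{-\theta r}$.
\item[(b)] Suppose that $g^1,g^2$ use $S^\varrho$ and $g^3$ uses $S^{\varrho'}$ with $\varrho'\ge\varrho$, or that $g^1,g^2$ use $S^\Z$ and $g^3$ uses $S^\full$. Then
\[
\PP\big(\mathsf E,\ g^3_s(0)\le g^1_s(0)\text{ for all }s\le\tau\big)\le C(1+\tau)e^{-\theta r}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
In the notation of Definition \ref{def:ordered}, define $\alpha_i\in[0,1]$ by $e^{\theta i}=\alpha_i+(1-\alpha_i)e^{\theta n}$. For small $\theta$,
\begin{equation}\label{eq:HC}
\EE\big[e^{\theta m(i)}\,\big|\,\Phi a^1,\Phi a^3\big]\le\alpha_i+(1-\alpha_i)e^{\theta k}.
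\end{equation}
Indeed, this is an equality if $i$ or $k$ belongs to $\{0,n\}$. Otherwise its first order term in $\theta$ is the strict inequality \eqref{eq:bias}.

We may switch off the clocks outside a large interval, since the bounds will not depend on it. Let $\mathcal E$ be generated by the clocks, the reservoir samples and the trajectories of $g^1$ and $g^3$. Given $\mathcal E$, the maps used at different rings are independent, and each is conditioned only on its values on $\eta^1$ and $\eta^3$. Put $Z=e^{\theta(g^2-g^1)}$ and $Z'=e^{\theta(g^3-g^1)}$. Consider the inequality
\begin{equation}\label{eq:super}
\EE[Z(x)\mid\mathcal E]\le p+Z'(x)\qquad\text{for all }x\in\Z.
\end{equation}
It holds initially with $p=1$.

After a ring, the value of $Z'$ at a point of the block is a convex combination of its values at the two endpoints, with weights $\alpha_i$ and $1-\alpha_i$. By \eqref{eq:HC}, the conditional mean of $Z$ is at most the same combination of its endpoint values. So rings preserve \eqref{eq:super}.

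In case (a), a reset makes $Z$ and $Z'$ constant on $\Z_{\le0}$, which also preserves \eqref{eq:super}. In case (b), after a reset we have $Z(x)\le Z(0)$ for $x\le0$. On the $\mathcal E$-measurable event in (b) we have $Z'(0)\le1$, so \eqref{eq:super} holds again with $p+1$ in place of $p$. Markov's inequality now gives $\PP(\mathsf E\mid\mathcal E)\le(p+1)e^{-\theta r}$, and the mean number of resets is $O(\tau)$.
\end{proof}

\begin{corollary}\label{cor:max}
Each of the following holds with overwhelming probability, uniformly in the initial height $f$, in $\tau=O(N^3)$ and in $0\le y\le N^3$.
\begin{enumerate}
\item[(a)] For adjacent intervals $J,J'$ sharing an endpoint, $S^\varrho_\tau f^{J\cup J'}(y)\le S^\varrho_\tau f^{J}(y)\vee S^\varrho_\tau f^{J'}(y)+\log^2N$.
\item[(b)] $0\le S^\varrho_\tau f(y)-\max_{0\le x\le N^4}S^\varrho_\tau f^{\{x\}}(y)\le\log^4N$.
\item[(c)] Fix $\varrho\le\varrho'$ and $k\in\Z$. If $S_\tau^{\varrho'}f(0)\le k+S_\tau^{\varrho'}\mathsf e(0)$, then
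\[
S^\varrho_\tau f(y)\le S^{\varrho'}_\tau f(y)\vee\big(k+S^\varrho_\tau\mathsf e(y)\big)+\log^2N.
\]
\end{enumerate}
\end{corollary}
\begin{proof}
Part (a) is a case of Lemma \ref{lem:max}(a). For (b), replace $f$ by $f^{[0,N^4]}$ using finite speed of propagation, and apply (a) along a dyadic subdivision. For (c), property (M2) shows that the hypothesis holds at all times $s\le\tau$. By (M1), we get $S_s^{\varrho'}f(0)\le k+S^\varrho_s\mathsf e(0)$ for all $s\le\tau$. Now apply Lemma \ref{lem:max}(b) with $g^1=k+S^\varrho\mathsf e$, $g^2=S^\varrho f$ and $g^3=S^{\varrho'}f$.
\end{proof}

\subsection{Fluctuations in the bulk}

\begin{lemma}\label{lem:bulk}
Let $h$ be the gas on $\Z$ started from $\nu_\rho$, with $\rho$ in a compact subset of $(0,1)$. Put $\bar h_s(x)=h_s(x)-\rho x+sj(\rho)$. If $\ell\ge1$, $\tau\le\ell^{3/2}$ and $\tau|j'(\rho)|\le\ell$, then for every $p\geq 1$,
\[
\Big\|\sup_{s\le\tau,\,|x|\le\ell}|\bar h_s(x)|\Big\|_p\le C_p\sqrt\ell.
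\]
\end{lemma}
\begin{proof}
We follow the method of \cite{EJS20}. Let $\rho=\rho(\mu)$, let $s^{-1/3}\le\lambda\le\theta$, and put $r=\lambda^2s$. Take $y=sj'(\rho)-C_1\lambda s$. Choose $C_1$ so that the function $\varphi$ of \eqref{eq:mgf}, at time $s$, satisfies $-C\lambda s\le\varphi'\le-4\lambda s$ on $[\mu-\lambda,\mu+2\lambda]$. Let $\varphi_k$ be the average of $\varphi$ over $[\mu+k\lambda,\mu+(k+1)\lambda]$.

Couple all product initial conditions monotonically, and evaluate all heights at $(s,y)$. By \eqref{eq:mgf} and Markov's inequality, each of
\[
h^{\mu,\mu-\lambda}\le\varphi_{-1}+r,\quad h^{\mu+\lambda,\mu}\le\varphi_0+r,\quad h^{\mu+2\lambda,\mu+\lambda}\le\varphi_1+r,\quad h^{\mu,\mu+\lambda}\ge\varphi_0-r
\]
fails with probability at most $e^{-\lambda r}$. By Lemma \ref{lem:max}(a), each of
\[
h\le h^{\mu,\mu-\lambda}\vee h^{\mu+\lambda,\mu}+r,\qquad h^{\mu,\mu+\lambda}\le h\vee h^{\mu+2\lambda,\mu+\lambda}+r
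\]
fails with probability at most $2e^{-\theta r}$. Since $\varphi_1\le\varphi_0-4r$, these six inequalities give $\varphi_0-2r\le h\le\varphi_{-1}+2r$. Thus $|\bar h_s(y)|\le Cr$.

At time $s$ the height is a random walk, so we deduce that $\PP(|\bar h_s(sj'(\rho))|>C\lambda^2s)\le Ce^{-c\lambda^3s}$. Beyond the range of $\lambda$, we use that $|h_s(x)-h_0(x)|$ is at most $R$ times a Poisson variable of mean $O(s)$. Therefore
\[
\|\bar h_s(x)\|_p\le C_p\big(1+s^{1/3}+|x-sj'(\rho)|^{1/2}\big).
\]
The field $\bar h$ has stationary increments in space and time, and the lemma follows by Kolmogorov's chaining argument.
\end{proof}

\subsection{Lower bounds}
For a height function $f$ at time $\tau$, write $\hat f(x)=f(x)-\varrho_*x+j_*\tau$.

\begin{lemma}\label{lem:step}
Let $\ell$ be large and $\tau\ge\ell^{6/5}$. If $\hat f\ge0$ on $[\ell,2\ell]$ at time $0$, then $\widehat{S^\full_\tau f}\ge-C\ell^2/\tau$ on $[\ell/2,4\ell]$, except with probability $C_p(\tau\ell^{-3/2})^p$.
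\end{lemma}
\begin{proof}
We may assume $\tau\le\ell^{3/2}$. It suffices to prove the bound on $J=[z-\ell/32,z+\ell/32]$ for each $z\in[\ell/2,4\ell]$. Put $\lambda=\ell/\tau$ and $x_\pm=3\ell/2\pm\ell/8$. Choose $\rho=\varrho_*+O(\lambda)$ with $\tau j'(\rho)=z-3\ell/2$, and let $\rho_\pm=\rho\pm c_1\lambda$. Let $v_\pm$ be the slope of the chord of $j$ between $\rho$ and $\rho_\pm$. Take $c_1$ so small that $\tau|v_\pm-j'(\rho)|\le\ell/32$.

Let $h^-,h,h^+$ be stationary evolutions on $\Z$, with densities $\rho_-,\rho,\rho_+$ and ordered increments. Add constants so that $\max_{[\ell,2\ell]}\hat h_0\in(-1,0]$ and $h^\pm_0(x_\pm)=h_0(x_\pm)$. By Lemma \ref{lem:bulk}, outside an event of probability $C_p(\tau\ell^{-3/2})^p$, we have for all $s\le\tau$ and $0\le x\le5\ell$
\[
\hat h_s(x)\ge-C\lambda\ell,\qquad\big|h_s^\pm(x)-h_s(x)\mp c_1\lambda(x-x_\pm-sv_\pm)\big|\le c_1\lambda\ell/32.
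\]
In particular $h_s(0)\le h^-_s(0)$ for all $s\le\tau$, and $h^\pm_\tau\le h_\tau-c_1\lambda\ell/32$ on $J$.

Let $r=c_1\lambda\ell/100$ and $g=h_0^{[x_-,\infty)}$. By (M1), $S^\full_sg(0)\le h_s(0)\le h_s^-(0)$. Parts (b) and (a) of Lemma \ref{lem:max} give, on $J$,
\[
h_\tau\le h^-_\tau\vee S^\full_\tau g+r,\qquad S^\full_\tau g\le S^\full_\tau h_0^{[x_-,x_+]}\vee S_\tau^\full h_0^{[x_+,\infty)}+r\le S^\full_\tau f\vee h^+_\tau+r.
\]
These fail with probability $O(\ell^3e^{-c\sqrt\ell})$. Together they force $S^\full_\tau f\ge h_\tau-2r$ on $J$.
\end{proof}

From now on we use the units \eqref{eq:scaling}. We write
\[
\bS^\varpi_tf(y)=(\sigma N)^{-1}\,\widehat{S^\varrho_{tT}f}(yN^2),
\]
and $\bS^\infty_t$ when the flow is $S^\full$. Thus $\bS_0f$ is the rescaled initial condition. For a macroscopic interval $J$ we write $f^{\langle J\rangle}=f^{N^2J}$.

\begin{proposition}\label{prop:lower}
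There are constants $C,C_p$ such that for fixed $0<t\le\ell^{3/2}$ and $\ell'\ge\ell$, each of the following fails with probability at most $C_p(t\ell^{-3/2})^p$ when $N$ is large.
\begin{enumerate}
\item[(a)] $\bS^\infty_t\mathsf e(y)\ge-Cy^2/t$ for all $y\in[\ell,\ell']$.
\item[(b)] $\bS^\infty_tf(0)\ge-C\ell^2/t$, for any given $f$ with $\bS_0f\ge0$ on $[\ell,2\ell]$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\ell_k=2^{-k}\ell N^2$, and choose $k_0$ so that $\ell_{k_0}$ is of order $N\sqrt\ell$. Let $\tau_1,\dots,\tau_{k_0}$ be proportional to $2^{-7k/4}$, with sum $tT$. Then $\tau_k\ge(2\ell_k)^{6/5}$ for large $N$. For (a), start from $\hat{\mathsf e}\ge-2\ell_{k_0}$ on $[\ell_{k_0},2\ell_{k_0}]$. Use Lemma \ref{lem:step} during a time $\tau_k$ to pass from $[\ell_k,2\ell_k]$ to $[\ell_{k-1},2\ell_{k-1}]$, for $k=k_0,\dots,1$. Step $k$ loses $C2^{-k/4}N\ell^2/t$ in height and fails with probability $C_p(2^{-k/4}t\ell^{-3/2})^p$. Summing gives (a) on $[\ell,2\ell]$, and we then sum over the intervals $[2^i\ell,2^{i+1}\ell]$. For (b), go through the same intervals in the opposite order, and finish using that heights are $1$-Lipschitz.
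\end{proof}

\subsection{Where the initial condition matters}
Proposition \ref{prop:mgf} gives upper bounds. Let $\varrho=\rho(\mu)$, and let $g$ have law $\nu_{\rho(\mu-\lambda)}$, with $\lambda=1/(\sigma N\sqrt\ell)$ and $\ell\le1$ fixed. Then for large $N$,
\begin{equation}\label{eq:upper}
\EE\exp\big(\ell^{-1/2}\,\bS^\varpi_tg(y)\big)\le\exp\big(C(y/\ell+t/\ell^{3/2})\big),
\end{equation}
where $C$ depends on $\varpi$. Since $\mathsf e\le g$, the variables $\bS^\varpi_t\mathsf e(y)$ are tight from above. Using the two parts of Proposition \ref{prop:lower} in succession, $\bS^\infty_t\mathsf e(0)$ is tight from below.

\begin{proposition}\label{prop:local}
Let $h$ have law $\nu_\varrho$. For fixed $\varpi\in\R$, $t,\e>0$ and $y\ge0$,
\begin{align}
\lim_{A\to\infty}\limsup_{N\to\infty}\PP\big(\bS^\varpi_th(y)-\bS_t^\varpi h^{\langle[0,A]\rangle}(y)>\e\big)&=0,\label{eq:far}\\
\lim_{\delta\to0}\limsup_{N\to\infty}\PP\big(\bS^\varpi_th(y)-\bS_t^\varpi h^{\langle[0,\delta]\rangle}(y)\le\delta\big)&=0.\label{eq:near}
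\end{align}
\end{proposition}
\begin{proof}
Let $h'$ have density $\varrho+\sigma/N$, with increments dominating those of $h$. By (M1) and Lemma \ref{lem:bulk}, $\bS_t^\infty h'(0)$ and $\bS^\infty_th'(y)$ are tight from above. Apply Corollary \ref{cor:max}(c) with $\varrho'=1$ and with $k$ a large multiple of $N$. It shows that $\bS^\varpi_th'(y)$ is tight from above. Comparing the initial conditions, with probability tending to one,
\[
\bS^\varpi_th^{\langle[A,\infty)\rangle}(y)\le\bS_t^\varpi h'(y)-A+1.
\]
On the other hand $\bS^\varpi_th(y)$ is tight from below, because $\bS^\varpi_th(0)\ge\bS^\infty_t\mathsf e(0)$ and the increments are stationary. So \eqref{eq:far} follows from Corollary \ref{cor:max}(a).

We turn to \eqref{eq:near}. Fix $\e>0$ and a large integer $n$. Let $\ell_k=4^{-k}\min(1,t^{2/3})$ and $t_k=\e'\ell_k^{3/2}$ for $1\le k\le n$, where $\e'=\e'(\e)$ is small. Take $\delta\le\ell_n$. Let $f_k$ be the lowest height function with $\bS_0f_k\ge0$ on $[\ell_k,2\ell_k]$. By (M2), the difference in \eqref{eq:near} is at least its value at time $t_k$ and position $0$. It is therefore at least
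\[
\min_{[\ell_k,2\ell_k]}\bS_0h+X_k-o(1),\qquad X_k=\bS^\infty_{t_k}f_k(0)-\bS^\varpi_{t_k}h^{\langle[0,\delta]\rangle}(0).
\]
We bound the first term of $X_k$ by Proposition \ref{prop:lower}(b). For the second, couple $h$ monotonically with the $g$ of \eqref{eq:upper} for $\ell=\ell_k$. Then $h^{\langle[0,\delta]\rangle}\le g+CN\sqrt{\ell_k}$ with probability tending to one. We find $A=A(\e)$, independent of $k$, $n$ and $\delta$, such that $\PP(X_k<-A\sqrt{\ell_k})\le\e$ for large $N$. So with probability at least $1-2\e$, the set $\mathcal K=\{k:X_k\ge-A\sqrt{\ell_k}\}$ has at least $n/2$ elements. This set is independent of the increments of $\bS_0h$ beyond $\delta$.

For a Brownian motion $W$ without drift, the events $\{\min_{[\ell_k,2\ell_k]}W\ge A'\sqrt{\ell_k}\}$ form a stationary mixing sequence with positive probability. By Chebyshev's inequality, the probability that none of them occurs among a given set of $n/2$ indices tends to zero as $n\to\infty$, uniformly in the set. Take $A'=A+4|\varpi|+2$. Letting $N\to\infty$, $\delta\to0$, $n\to\infty$ and $\e\to0$, in this order, proves \eqref{eq:near}.
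\end{proof}

\section{Asymptotic duality}\label{sec:duality}

For an ordered gas and $x\in N^{-2}\Z\cap[0,N^2]$, define $\mathbf G_s(x,y)$ by
\[
\bS^\varpi_sf^{\langle\{x\}\rangle}(y)=\bS_0f(x)+\mathbf G_s(x,y).
\]
It does not depend on $f$. Consider a function $F(H)=\exp(\I\sum_k\lambda_kH(y_k))$ of finitely many heights. For any continuous path $H$, put
\begin{equation}\label{eq:V}
V_s(H)=\EE\,F\Big(\max_x\big[H(x)+\mathbf G_s(x,\cdot)\big]\Big).
\end{equation}
This function is Lipschitz for the uniform norm, with constant $\sum|\lambda_k|$. By Corollary \ref{cor:max}(b),
\begin{equation}\label{eq:vV}
v_s(h):=\EE\,F(\bS_s^\varpi h)=V_s(\bS_0h)+O(N^{-1}\log^4N),
\end{equation}
uniformly in $h$ and in bounded $s$.

\begin{theorem}\label{th:duality}
Let $\varpi>0$ and $t>0$. Consider two ordered gases, each scaled by \eqref{eq:scaling} with its own constants and with the same $N$ and $\varpi$. Let $F_1,F_2$ be as above, with the same value $\lambda$ of $\sum_k\lambda_k$. Let $V^1,V^2$ be the corresponding functions \eqref{eq:V}. If $B^1,B^2$ are independent copies of $B$, then
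\[
\lim_{N\to\infty}\EE\Big[\big(V^1_t(B^1)F_2(B^2)-F_1(B^1)V^2_t(B^2)\big)\,e^{-\I\lambda\inf(B^1+B^2)}\Big]=0.
\]
\end{theorem}

The proof has four steps.
\begin{enumerate}
\item We regularize the infimum and interpolate between the two terms.
\item We replace the microscopic currents by squares of Brownian increments.
\item We integrate by parts.
\item We bound the resulting term by a correlation inequality.
\end{enumerate}
We use the coupling of \cite{KMT75}, in which a rescaled $\nu_\varrho$ height function stays within $N^{-1}\log^2N$ of $B$ on $[0,N^2]$ with overwhelming probability. Since $\chi(\varrho)=\chi_*+O(1/N)$, the Brownian motion that it provides has variance $2+O(1/N)$. We rescale it to have variance $2$. This moves it by $O(N^{-1/2}\log^2N)$ on $[0,N\log N]$, and by $O(N^{-1}\log N)$ on compact sets. By finite speed of propagation, the maximum in \eqref{eq:V} may be restricted to $[0,N\log N]$ without affecting \eqref{eq:vV}, and we make this restriction from now on.

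\medskip
\textit{Step (1):} Let $\phi$ be a smooth probability density supported in $[1,2]$, and let $\phi_\delta=\delta^{-1}\phi(\cdot/\delta)$. For a continuous path $U$, put
\[
U_\delta(z)=\int\phi_\delta(x-z)U(x)\,\mathrm dx,\qquad Y(U)=-\frac1\beta\log\int_0^\Lambda e^{-\beta U_\delta(z)}\,\mathrm dz,\qquad\Theta=e^{-\I\lambda Y}.
\]
We will let $N\to\infty$, $\beta\to\infty$, $\Lambda\to\infty$ and $\delta\to0$, in this order. In Steps (1) and (2), constants may depend on $\beta,\Lambda,\delta$.

The derivative of $Y$ is the probability density $\psi(x)=\int\phi_\delta(x-z)\,\mathfrak m(\mathrm dz)$, where $\mathfrak m$ is the probability measure on $[0,\Lambda]$ proportional to $e^{-\beta U_\delta}$. It is supported in $[\delta,\Lambda+2\delta]$, and its derivatives in $x$ are bounded independently of $U$. Both $Y$ and $\psi(x)$ are Lipschitz functions of $U\in L^1$.

Let $h^1,h^2$ be independent stationary initial conditions for the two gases. Evaluate $\Theta$ and $\psi$ at $U=\bS_0h^1+\bS_0h^2$, and set
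\[
\mathcal I(s)=\EE\big[v^1_s(h^1)\,v^2_{t-s}(h^2)\,\Theta\big].
\]
Since $\varpi>0$, $Y(B^1+B^2)$ converges to $\inf(B^1+B^2)$ in the limits above. So it suffices to show that $\mathcal I(t)-\mathcal I(0)\to0$.

The derivative $\mathcal I'(s)$ is the difference of two terms, one for each gas. We treat the first, and drop the index $1$ from its constants. We have $\partial_sv^1_s=T(L+\I\lambda j_*/(\sigma N))v^1_s$. The function $\Theta$ is local in $h^1$, and its charge is opposite to that of $v^1_s$, so we may move $L$ onto it. The reservoir does not contribute, because $\psi$ vanishes near $0$.

Write $g_x$ for the translate by $x$ of a local function $g$. Define $\mathsf j$ by $L^*h(x)=\mathsf j_x$, so that $\EE_\rho[\mathsf j]=j(\rho)$. Let $\psi_x=\sigma N^3\,\partial Y/\partial h^1(x)$. This is an average of $\psi$ near $x/N^2$, and $\sum_x\psi_x=N^2$. The second derivatives of $\Theta$ in the heights are $O(N^{-6})$, and $O(N^2)$ blocks are involved. So the first term of $\mathcal I'(s)$ equals
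\begin{equation}\label{eq:first}
-\frac{\I\lambda}{\chi_*\Gamma}\,\EE\big[v^1_sv^2_{t-s}\,\Theta\,\Xi(\mathsf j)\big]+O(N^{-1}),\qquad\Xi(g):=\sum_x\psi_x\,(g_x-j_*).
\end{equation}

\medskip
\textit{Step (2):} This step is a second order Boltzmann--Gibbs principle. The dyadic scheme is that of \cite{GJ14}, but on large blocks we use \eqref{eq:V} in place of the Dirichlet form.

Let $g$ depend on $K$ consecutive sites, with mean $j(\varrho)=j_*+O(N^{-2})$ and standard deviation $\varsigma$. Sums of $O(N^2)$ consecutive terms $g_x-j(\varrho)$ have $L^2$ norm $O(N\sqrt K\varsigma)$. Summation by parts then gives, for shifts $|u|\le N^{7/4}$,
\begin{equation}\label{eq:sbp}
\|\Xi(g)\|_2\le C(1+N\sqrt K\varsigma),\qquad\|\Xi(g)-\Xi(g_u)\|_2\le C|u|\sqrt K\varsigma/N.
\end{equation}
In particular we may shift $\mathsf j$ so that it depends on positive sites only. Let $\bar\eta=K^{-1}(\eta_1+\dots+\eta_K)$ and $\mathsf J^K=\EE[\mathsf j\mid\bar\eta]$. A computation on monomials gives
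\begin{equation}\label{eq:ensembles}
\mathsf J^K=j(\bar\eta)-\frac{\chi(\bar\eta)j''(\bar\eta)}{2K}+O(K^{-2}).
\end{equation}
As $j'(\varrho)=O(1/N)$, the standard deviation of $\mathsf J^K$ is $O(1/K)$ for $K\le N^2$. Let $K_0$ and $K_1$ be the largest powers of $2$ below $N^{1/4}$ and $N^{7/4}$.

Suppose that $W$ is a function of $\eta_1,\dots,\eta_K$ whose conditional mean given their sum is zero. Then for any bounded $\mathcal F$,
\begin{equation}\label{eq:shuffle}
\EE[\mathcal F\,W_x]=\EE[(\mathcal F-\mathcal F')W_x],
\end{equation}
where the prime means that $\eta_{x+1},\dots,\eta_{x+K}$ have been shuffled uniformly. The shuffle changes the heights only in $(x,x+K)$.

\emph{From $\mathsf j$ to $\mathsf J^{K_0}$.} Use \eqref{eq:shuffle} with $W=\mathsf j-\mathsf J^{K_0}$ and $\mathcal F=v^1_sv^2_{t-s}\Theta\psi_x$. The shuffle changes $\Theta\psi_x$ by $O(K_0^2N^{-3})$, which sums over $x$ to $o(1)$. The spectral gap of symmetric exclusion on $K_0$ sites is of order $K_0^{-2}$. With the Cauchy--Schwarz inequality, the changes of $v^1_s$ therefore sum in mean to at most $CNK_0^{3/2}\mathcal D(v^1_s)^{1/2}$. By \eqref{eq:energy}, $\int_0^t\mathcal D(v^1_s)\,\mathrm ds\le C/T$. After integration in $s$ the error is $O(K_0^{3/2}N^{-1/2})=o(1)$.

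Next we replace $v_s^1$ by $V^1_s(\bS_0h^1)$. By \eqref{eq:vV} and \eqref{eq:sbp}, this costs $O(K_0^{-1/2}\log^4N)$.

\emph{From $\mathsf J^K$ to $\mathsf J^{2K}$, for $K_0\le K<K_1$.} By \eqref{eq:sbp}, replacing $\mathsf J^K$ by $\frac12(\mathsf J^K+\mathsf J^K_K)$ costs $O(\sqrt K/N)$. Use \eqref{eq:shuffle} on $2K$ sites, with $W=\frac12(\mathsf J^K+\mathsf J^K_K)-\mathsf J^{2K}$. With overwhelming probability, $|W_x|\le CK^{-1}\log^2N$ by \eqref{eq:ensembles}, and the shuffle moves the rescaled height by at most $\Delta=CN^{-1}\sqrt K\log N$. The changes of $\Theta\psi_x$ then sum to $O(K\Delta)$.

A maximum in \eqref{eq:V} changes by at most $\Delta$. It changes only if its leftmost maximizer, before or after the shuffle, lies in the shuffled block. The two configurations have the same law, and a given point lies in at most $2K$ of the blocks. So the changes of $V^1_s$ also sum in mean to $O(K\Delta)$. The cost of the step is $O(N^{-1}\sqrt K\log^3N)$, and these costs add up to $o(1)$.

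\emph{The scale $K_1$.} Let $\kappa=K_1/N^2$ and $\nabla H(x)=(H(x+\kappa)-H(x))/\kappa$. Expand \eqref{eq:ensembles} at $\varrho_*$. Since $N^2K_1^{-3/2}=O(N^{-5/8})$, we have with overwhelming probability
\[
\Xi(\mathsf J^{K_1})=-\frac{\chi_*\Gamma}{4}\int\psi(x)\Big((\nabla\bS_0h^1(x))^2-\frac2\kappa\Big)\mathrm dx+o(1).
\]
This is $O(N^{1/4}\log^2N)$. So we may replace the rescaled heights by $B^1,B^2$ everywhere, and $v^2$ by $V^2$.

The constants of the gas now cancel in \eqref{eq:first}. Subtracting the term of the second gas, we obtain
\begin{equation}\label{eq:gaussian}
\mathcal I(t)-\mathcal I(0)=\frac{\I\lambda}4\int_0^t\EE\Big[V^1_s(B^1)V^2_{t-s}(B^2)\,\Theta\int\psi\,\nabla U\,\nabla X\Big]\mathrm ds+o(1),
\end{equation}
where $U=B^1+B^2$ and $X=B^1-B^2$.

\medskip
\textit{Step (3):} The process $X$ is a Brownian motion with variance $4$ and no drift. It is independent of $U$, while $\Theta$ and $\psi$ depend only on $U$. We have
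\[
\int\psi\,\nabla U\,\nabla X=\int\xi\,\mathrm dX,\qquad \xi(x)=\frac1\kappa\int_{x-\kappa}^x\psi\,\nabla U.
\]
Given $U$, the product $V^1_s(\frac{U+X}2)V^2_{t-s}(\frac{U-X}2)$ is a Lipschitz function of finitely many values of $X$. Gaussian integration by parts replaces $\int\xi\,\mathrm dX$ by four times the derivative of this product in the direction $x\mapsto\int_0^x\xi$. The product is unchanged when a constant is added to $X$, because $F_1$ and $F_2$ have the same $\lambda$. So, up to sign, we may use the direction $x\mapsto\int_x^\infty\xi$ instead.

Each maximum in \eqref{eq:V} is almost surely attained at a unique point $\gamma$, and its derivative is evaluation at $\gamma$. The expectation in \eqref{eq:gaussian} is thus bounded by a fixed finite combination of terms $\EE|\int_\gamma^\infty\xi|$. In each of them, $\gamma$ maximizes $B^i+\mathbf G$ for some $i\in\{1,2\}$ and some $\mathbf G$ independent of $(B^1,B^2)$. By Corollary \ref{cor:max}(b) and \eqref{eq:near}, for each $s\in(0,t)$,
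\begin{equation}\label{eq:noatom}
\lim_{\e\to0}\limsup_{N\to\infty}\PP(\gamma\le\e)=0.
\end{equation}

As $N\to\infty$, $\int_x^\infty\xi$ converges to $\int_x^\infty\psi\,\mathrm dU=-\psi(x)U(x)-\int_x^\infty\psi'U$. As $\beta\to\infty$, the measure $\mathfrak m$ concentrates at the minimizer of $U_\delta$ on $[0,\Lambda]$. This minimizer is almost surely unique, since $U_\delta$ is a continuous Gaussian process with nondegenerate increments. As $U$ has positive drift, it equals the minimizer $z$ of $U_\delta$ on $[0,\infty)$, except with probability $O(e^{-c\Lambda})$. Hence, after the first three limits, $\int_x^\infty\xi$ becomes
\[
\zeta(x)=\int_x^\infty\phi_\delta(y-z)\,\mathrm dU(y).
\]
These convergences hold in $L^1$, uniformly in $x$, so they do not depend on the law of $\gamma$.

We have $\zeta(x)=0$ for $x\ge z+2\delta$. If $0\le x<z$, then $z$ is an interior minimum, so $\zeta(x)=U_\delta'(z)=0$. On $[z,z+2\delta]$, we have $|\zeta|\le C\delta^{-1}\osc_{[z,z+2\delta]}U$. From here on, constants do not depend on $\delta$. For integers $m\ge0$, put
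\[
I_m=[m\delta,(m+3)\delta],\qquad O_m=1+\delta^{-1/2}\osc_{I_m}U,\qquad\mathsf A_m=\{m\delta\le z\le(m+1)\delta\}.
\]
Then
\begin{equation}\label{eq:zeta}
\EE|\zeta(\gamma)|\le C\delta^{-1/2}\sum_{m\ge0}\EE\big[O_m\mathbf 1_{\mathsf A_m}\mathbf 1_{\gamma\in I_m}\big].
\end{equation}

\medskip
\textit{Step (4):} Let $\mathcal G_m$ be generated by $\mathbf G$ and by the increments of $B^1$ and $B^2$ in $I_m$. Suppose that we increase the increments of $B^1,B^2$ to the right of $I_m$ and decrease those to the left. This raises both paths outside $I_m$, relative to their values in $I_m$. It preserves the event $\mathsf A_m$ and the event $\{\gamma\notin I_m\}$. The increments are independent, so Harris's inequality gives
\begin{equation}\label{eq:harris}
\PP(\mathsf A_m,\gamma\in I_m\mid\mathcal G_m)\le\PP(\mathsf A_m\mid\mathcal G_m)\,\PP(\gamma\in I_m\mid\mathcal G_m).
\end{equation}

We claim that
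\begin{equation}\label{eq:arcsine}
\PP(\mathsf A_m\mid\mathcal G_m)\le C\,O_m^2\,\sqrt{\delta/(m+1)}.
\end{equation}
Let $W$ be a Brownian motion with drift at most $Cn^{-1/2}$, and let $r\ge1$. We use the classical barrier estimate
\[
\PP\big(W(x)\ge-r-x^{1/4}\text{ for all }x\le n\big)\le Cr/\sqrt n,
\]
which follows from Girsanov's formula and comparison with the three-dimensional Bessel process. For bounded drift, it implies the same bound for the event $\{W(x)+\osc_{[x,x+2]}W\ge-r\text{ for all }x\le n\}$. To see this, decompose according to the last integer $k\le n$ with $\osc_{[k,k+3]}W>k^{1/4}$. Such an oscillation has probability $O(e^{-c\sqrt k})$, and for $k\le n/2$ we apply the barrier estimate from time $k+3$.

On $\mathsf A_m$, the averages $U_\delta$ to the right of $I_m$ all exceed $U((m+3)\delta)-O_m\sqrt\delta$. Those to the left exceed $U(m\delta)-O_m\sqrt\delta$. Given $\mathcal G_m$, these two events are independent. After Brownian scaling, the bound above applies to them with $r=O_m$, and with $n$ of order $1/\delta$ and $m$ respectively. This proves \eqref{eq:arcsine}.

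The variable $\mathcal O=\sup_m(m+1)^{-1/4}O_m^3$ is bounded in $L^2$, uniformly in $\delta\le1$. Combining \eqref{eq:zeta}, \eqref{eq:harris} and \eqref{eq:arcsine},
\[
\EE|\zeta(\gamma)|\le C\sum_m\frac{\EE[O_m^3\mathbf 1_{\gamma\in I_m}]}{\sqrt{m+1}}\le C\,\EE\big[\mathcal O\,(1+\gamma/\delta)^{-1/4}\big]\le C\,\EE\big[(1+\gamma/\delta)^{-1/2}\big]^{1/2}.
\]
The right side is bounded. By \eqref{eq:noatom}, it tends to zero as $N\to\infty$ and then $\delta\to0$. Integrating over $s$ completes the proof of Theorem \ref{th:duality}. \qed

\section{Convergence to the half-space KPZ fixed point}\label{sec:stationary}

\subsection{Two times, away from the critical point}

\begin{proposition}\label{prop:twotime}
Let $\varpi\ne0$ and $t>0$. For every gas satisfying \textup{(H1)--(H3)} and started from $\nu_\varrho$, the pair $(H(0,\cdot),H(t,\cdot))$ converges in law to $(\mathfrak h^\varpi(0,\cdot),\mathfrak h^\varpi(t,\cdot))$, locally uniformly.
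\end{proposition}
\begin{proof}
At both times the height is a random walk, so it suffices to consider finite-dimensional distributions. For TASEP, the statement follows from (L1), (L2) and \eqref{eq:far}.

Let $\varpi>0$ and consider an ordered gas. Fix $F_1$ with $\lambda\ne0$. Let $\Delta_N(B)$ be the difference between $V_t(B)$ for this gas and $V_t(B)$ for TASEP. Let $\Delta(B)$ be any weak limit point of $\Delta_N(B)$ in $L^2$. Apply Theorem \ref{th:duality} to our gas and TASEP, and then to two copies of TASEP. Subtracting,
\[
\EE\big[\Delta(B^1)F_2(B^2)\,e^{-\I\lambda\inf(B^1+B^2)}\big]=0.
\]
Since $B^2(0)=0$, the constraint on the coefficients of $F_2$ can be met using the point $0$. So the variables $F_2(B^2)$ span a dense subspace of $L^2$. Therefore
\[
\EE\big[\Delta(B)\,e^{-\I\lambda\inf(B+g)}\big]=0
\]
for almost every path $g$ of $B^2$, and also after adding any constant to $g$.

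With positive probability, $B^2$ is uniformly close to a prescribed continuous function on a compact interval, and never falls by more than $1$ below its final value afterwards. We may thus let $g$ approach the function equal to $c_k$ at given points $0=y_0<\dots<y_n$, and to $+\infty$ elsewhere. By bounded convergence,
\[
\EE\big[\Delta(B)\,e^{-\I\lambda\min_k(B(y_k)+c_k)}\big]=0\qquad\text{for all }c_0,\dots,c_n.
\]
Differentiating in $c_0$ gives $\EE[\Delta(B)\prod_{k\ge1}\mathbf 1_{B(y_k)>c_0-c_k}]=0$. Hence $\Delta=0$.

By \eqref{eq:vV}, the joint characteristic functions of $(H(0,\cdot),H(t,\cdot))$ thus have the same limit as for TASEP whenever $\lambda\ne0$. Convergence of characteristic functions almost everywhere implies weak convergence. This proves the statement for ordered gases and $\varpi>0$. By Proposition \ref{prop:vitali} it holds for all gases and $\varpi>0$.

Now let $\varpi<0$. The process $x-h_{tT-\tau}(x)$ is, up to an additive constant, the height function of a stationary half-line gas. That gas is obtained by reversing time and exchanging particles with holes. It has flux $j(1-\rho)$ and reservoir density $1-\varrho$. So it satisfies (H1)--(H3), and its parameter is $-\varpi>0$. The transformation acts on $H$ in the same way for every gas, and it maps TASEP to itself. Hence the limit is again the same as for TASEP.
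\end{proof}

\subsection{Initial data on an interval}
We pass to deterministic data by conditioning the stationary measure, as in \cite{ACH24}.

\begin{proposition}\label{prop:window}
Consider an ordered gas, $\varpi\in\R$, $t>0$, and a compact interval $J\subset[0,\infty)$ of positive length. If $\bS_0f_N$ converges uniformly on $J$ to a continuous function $f$, then $\bS^\varpi_tf_N^{\langle J\rangle}$ converges in law, locally uniformly, to
\begin{equation}\label{eq:windowlimit}
y\longmapsto\max_{x\in J}\big(f(x)+\cL^\varpi(x,0;y,t)\big).
\end{equation}
\end{proposition}
\begin{proof}
First let $\varpi\ne0$. Fix a small $\e$ and a large $A$, and let $x_*=1+\max J$. Let $f^+$ equal $f+2\e$ on $J$ and $-A$ at distance more than $\e$ from $J$. Let $f^-$ equal $f-2\e$ at the points of $J$ at distance more than $\e$ from its endpoints, and $-A$ outside the interior of $J$. Interpolate linearly in between. Let $h^\pm$ have law $\nu_\varrho$, be shifted so that $\bS_0h^\pm(0)\to f^\pm(0)$, and be conditioned on $\sup_{[0,x_*]}|\bS_0h^\pm-f^\pm|<\e$.

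The conditioning event has positive limiting probability and a null boundary. By Proposition \ref{prop:twotime}, $\bS_t^\varpi h^\pm$ converges to the half-space KPZ fixed point started from the conditioned Brownian motion. By (L2), both limits tend to \eqref{eq:windowlimit} as $A\to\infty$ and $\e\to0$.

For large $N$ we have $f_N^{\langle J\rangle}\le h^+$, which gives the upper bound. For the lower bound, let $\tilde h$ have law $\nu_\varrho$ and the same increments as $h^-$ beyond $x_*$. Split $h^-$ at the endpoints of $J$. The middle piece is at most $f_N^{\langle J\rangle}$. With probability close to one for large $A$, the outer pieces are at most $\tilde h-\sigma NA/2$. By Corollary \ref{cor:max}(a),
\[
\bS^\varpi_th^-\le\bS^\varpi_tf_N^{\langle J\rangle}\vee\big(\bS^\varpi_t\tilde h-A/2\big)+o(1)
\]
on compact sets. Since $\bS^\varpi_t\tilde h$ is tight, the lower bound follows.

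For $\varpi=0$, (M1) gives $\bS^{\e}_t\le\bS^0_t\le\bS^{-\e}_t$. We let $\e\to0$ and use (L4).
\end{proof}

\subsection{Proof of Theorem \ref{th:A}}
By Proposition \ref{prop:vitali}, we may assume that the gas is ordered. Let $F$ be a bounded Lipschitz function of finitely many heights, and set
\[
\mathcal P^A_tF(f)=\EE\,F\Big(\max_{0\le x\le A}\big(f(x)+\cL^\varpi(x,0;\cdot,t)\big)\Big).
\]
This is a bounded continuous function of $f|_{[0,A]}$. By \eqref{eq:far} and Proposition \ref{prop:window},
\[
\EE\big[F(H(t,\cdot))\,\big|\,h_0\big]-\mathcal P^A_tF(H(0,\cdot))\longrightarrow0
\]
in probability, as $N\to\infty$ and then $A\to\infty$. By stationarity, the same holds for the evolution of $H-H(s,0)$ from any time $s$. The theorem follows by induction on the number of times. At each step we use the Markov property of the gas, and the composition law and independence properties of $\cL^\varpi$. \qed

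\section{Fluctuations of the current from the empty initial condition}\label{sec:transition}

We now prove Theorem \ref{th:B}. Choose $N$ so that $T=\tau$. Then $\sigma N=(\chi_*^2\Gamma\tau/2)^{1/3}$ and $\mathsf N(\tau)=-S^\varrho_\tau\mathsf e(0)$, so that $\mathcal X(\tau)=H(1,0)$.

\subsection{The critical window}
Let $f$ be a height function with $|\hat f|\le1$. We have $\mathsf e\le f^{\langle[0,\e]\rangle}+1$. So Proposition \ref{prop:window} bounds $\bS^\varpi_t\mathsf e$ from above by a process converging to $\max_{x\le\e}\cL^\varpi(x,0;\cdot,t)$.

For a lower bound, let $t_0=\e^{3/2}/A$. By (M1) and Proposition \ref{prop:lower}(a), $\bS^\varpi_{t_0}\mathsf e\ge-CA\sqrt\e$ on $[\e,2\e]$, except with probability $O(1/A)$. On this event, Proposition \ref{prop:window} bounds $\bS_t^\varpi\mathsf e$ from below by a process converging to
\[
\max_{\e\le x\le2\e}\cL^\varpi(x,t_0;\cdot,t)-CA\sqrt\e.
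\]
Letting $\e\to0$ and then $A\to\infty$ proves (4). Part (2) follows from (4) and (L3).

\subsection{The maximal current phase}
Let $\varrho>\varrho_*$ be fixed. By (M1), for every $\varpi\in\R$ and large $N$,
\[
\bS^\infty_1\mathsf e(0)\le\mathcal X(\tau)\le\bS_1^\varpi\mathsf e(0).
\]
By (4) and (L3), the law of the right side tends to the GSE law as $N\to\infty$ and then $\varpi\to\infty$. It remains to bound the left side from below by $\cL^\infty(0,0;0,1)$. We first show that the reservoir density has little effect over a short time and away from the boundary.

Fix $J=[\e,\Lambda]$ and a small $\delta>0$. Suppose that $\bS_0f_N\to f$ uniformly on $J$, with $|f|\le\delta^{-3/4}$, and write $g=f_N^{\langle J\rangle}$. Each of the following fails with probability $O(\delta^2)+o(1)$:
\[
\bS^1_\delta g(0)\le\delta^{-3/4}+1,\qquad\min_J\bS^1_\delta g\ge-\delta^{-3/4}-1,\qquad\max_J\bS^1_\delta\mathsf e\le1-\frac{\e^2}{4\delta},\qquad\bS^\infty_\delta\mathsf e(0)\ge-1.
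\]
The first three follow from Proposition \ref{prop:window} and (L2); for the third we bound $\mathsf e$ by flat data on $[0,\e/2]$. The fourth follows from the two parts of Proposition \ref{prop:lower}, with $t=\delta/2$ and $\ell=\delta^{3/5}$.

Apply Corollary \ref{cor:max}(c) with $\varrho'=1$ and $k=3\delta^{-3/4}\sigma N$. The first and fourth bounds give its hypothesis. The other two show that on $J$ the maximum in its conclusion is attained by the first term. Together with (M1), this gives
\begin{equation}\label{eq:wall}
\sup_J\big|\bS^\infty_\delta g-\bS^1_\delta g\big|=o(1)\qquad\text{except with probability }O(\delta^2)+o(1).
\end{equation}

Let $t_0=\e^{3/2}/A$ as before, and choose $\delta$ so that $n=(1-2t_0)/\delta$ is an integer. By Proposition \ref{prop:lower}(a), $\bS^\infty_{t_0}\mathsf e(y)\ge f_0(y):=-Cy^2/t_0$ on $J$, except with probability $O(1/A)$. Start from an approximation of $f_0$ and run $\bS^\infty$ for $n$ steps of duration $\delta$. Before each step, replace the height function $h$ by $h^{\langle J\rangle}$, which can only lower it. We compare the result with the chain
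\[
f_{i+1}(y)=\max_{x\in J}\big(f_i(x)+\cL^1(x,i\delta;y,(i+1)\delta)\big),\qquad y\in J.
\]
By (L2), each step increases $\sup_J|f_i|$ by at most $\delta^{3/10}$, except with probability $O(\delta^2)$. So for small $\delta$, all the $f_i$ are bounded by $\delta^{-3/4}$, except with probability $O(\delta)$. Apply \eqref{eq:wall} and Proposition \ref{prop:window} at each of the $n$ steps. They show that the lattice chain can be coupled to end within $o(1)$ of $f_n$, except with probability $O(\delta)+o(1)$.

Now use the second coupling of (L4). By (L2), for $y\in[0,\e]$, the value $\cL^\infty(0,0;y,n\delta)$ is a sum of $n$ terms along a sequence of intermediate points. These points are bounded by a random constant that does not depend on $\delta$. So, except with a probability that vanishes as $\Lambda\to\infty$ uniformly in $\delta$,
\[
f_n(y+\e)\ge f_0(\e)+\cL^\infty(0,0;y,1-2t_0)\qquad\text{for all }y\in[0,\e].
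\]
During the remaining time $t_0$ we apply Proposition \ref{prop:lower}(b) with $\ell=\e$. Outside the exceptional events,
\[
\bS^\infty_1\mathsf e(0)\ge\min_{0\le y\le\e}\cL^\infty(0,0;y,1-2t_0)-CA\sqrt\e-o(1).
\]
Letting $N\to\infty$, $\delta\to0$, $\Lambda\to\infty$, $\e\to0$ and $A\to\infty$, in this order, proves (1).

\subsection{The low density phase}
Let $\varrho=\rho(\mu)<\varrho_*$. Let $h\le h^*$ be coupled initial conditions with laws $\nu_\varrho$ and $\nu_{\varrho_*}$. By Theorem \ref{th:A} and part (2), $S^{\varrho_*}_\tau h^*(0)-S^{\varrho_*}_\tau\mathsf e(0)$ is $O(\tau^{1/3})$ in probability. Apply Corollary \ref{cor:max}(c) with $\varrho'=\varrho_*$ and $y=0$, together with (M1). We get
\begin{equation}\label{eq:close}
0\le S^\varrho_\tau h(0)-S^\varrho_\tau\mathsf e(0)=O(\tau^{1/3})\qquad\text{in probability}.
\end{equation}

For complex $\lambda$, define
\[
\mathcal R_K=\prod_{x=1}^K\frac{e^{-\lambda\eta_x}}{\EE\,e^{-\lambda\eta_x}},\qquad G_K(\lambda)=\EE\big[e^{\lambda S^\varrho_\tau h(0)}\,\mathcal R_K\big],
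\]
where $\eta$ is the initial configuration. By finite speed of propagation, $|G_{K+1}-G_K|\le e^{-K}$ on a fixed disc around $0$, for all $K\ge C_0\tau$. So $G_K$ converges to an analytic function as $K\to\infty$. For real $\lambda$, the factor $\mathcal R_K$ changes the initial density to $\rho(\mu-\lambda)$ on $[1,K]$. By \eqref{eq:mgf}, the limit is $\exp(-\tau\int_{\mu-\lambda}^\mu j(\rho(m))\,\mathrm dm)$, and this extends to the disc.

Take $K=C_0\tau$ and $\lambda=\I u/\sqrt\tau$, with $u\in\R$. Then $\mathcal R_K$ has mean one, is bounded in $L^2$, and is independent of $S^\varrho_\tau\mathsf e$. By \eqref{eq:close},
\[
\EE\,e^{\lambda(j(\varrho)\tau-\mathsf N(\tau))}=\exp\Big(\tau\int_{\mu-\lambda}^\mu\big(j(\varrho)-j(\rho(m))\big)\mathrm dm\Big)+o(1)\longrightarrow e^{-\chi(\varrho)j'(\varrho)u^2/2}.
\]
This proves (3), and completes the proof of Theorem \ref{th:B}. \qed

\end{document}
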